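\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\spe}{\mathrm{sp}}

\begin{document}

\title[The failure of the Manin-Drinfeld principle]{The Manin-Drinfeld principle fails for a positive proportion of the subgroups of $\Gamma(2)$}
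\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a subgroup of finite index of the modular group with at least two cusps, for instance $\Ga(2)$. We show that a positive proportion of the subgroups of index $n$ of $\Ga$ violate the Manin-Drinfeld principle, as $n$ tends to infinity. More precisely, for every $k$, a positive proportion of them have a cuspidal group of rank at least $k$. The reason is that several cusps come close together at a large prime dividing the sum of their widths. We prove this without any equation for the curves, by following a $p$-adic radius of convergence along a Hurwitz curve.
\end{abstract}

\subjclass[2020]{Primary: 11G32, Secondary: 11F11, 11G30, 14G22, 14H30}
\keywords{Non-congruence subgroups, cuspidal divisors, dessins d'enfants, Hurwitz curves}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

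A subgroup $\Ga$ of finite index of $\PSL_2(\Z)$ gives rise to a compact modular curve $X_\Ga$, defined over $\bar\Q$. The differences of its cusps generate the \emph{cuspidal group} of $\Ga$ inside the Jacobian. The \emph{Manin-Drinfeld principle} holds for $\Ga$ when this group is finite. This is so for congruence subgroups \cite{Manin,Drinfeld}, and for the subgroups of $\bar\Ga(2)=\Ga(2)/\{\pm1\}$ attached to the Fermat curves \cite{Rohrlich}. It is not so in general, since Belyi's theorem \cite{Belyi} places any finite set of algebraic points of a curve over $\bar\Q$ among the cusps.

Criteria for the principle are due to Scholl \cite{Scholl}, to K. Murty and Ramakrishnan \cite{MR}, to Burrin \cite{Burrin}, and to Banerjee and Merel \cite{BM1}. They ask whether certain analytic quantities are rational or algebraic, which is hard to decide for a given subgroup. In \cite{BM2}, Banerjee and Merel disprove the principle for the fifth Heisenberg curve, by reducing an explicit model at $2$ and at $11$. Buonerba \cite{Buonerba} constructs \'etale coverings of one fixed curve whose cuspidal groups have arbitrarily large rank.

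These examples all start from equations. They say nothing about a subgroup described only by the permutations of its cosets, and they leave room for the failure of the principle to be a rare event. We show that it is not.

\begin{theorem}
\label{main}
For every integer $k\ge1$ there exists $\delta_k>0$ with the following property. Let $\Ga$ be a subgroup of finite index of $\PSL_2(\Z)$ with at least two cusps. For all large $n$, a proportion at least $\delta_k$ of the subgroups of index $n$ of $\Ga$ have a cuspidal group of rank $\ge k$.
\end{theorem}

The main case is $\Ga=\bar\Ga(2)$, whose subgroups account for all dessins d'enfants. The theorem also covers the triangle groups $\Ga_0(2)$ and $\Ga_0(3)$. In these three cases the coverings are rigid, so there is no parameter that one could take to be generic.

\begin{cor}
\label{maincor}
Let $k\ge1$. For $n$ large, a proportion bounded away from $0$ of the subgroups of index $n$ of $\bar\Ga(2)$ have both of the following properties.
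\begin{enumerate}
\item The Eisenstein series of weight $2$ attached to some cuspidal divisor of degree $0$ has a transcendental Fourier coefficient.
\item The Belyi map is defined over its field of moduli, and the Jacobian has Mordell-Weil rank $\ge k$ over that field.
\end{enumerate}
\end{cor}

Theorem \ref{main} is a consequence of a statement on the $p$-adic position of the cusps.

\begin{theorem}
\label{collision}
For every integer $r\ge1$ there exists $\epsilon>0$ with the following property. Let $\Ga$ be as in Theorem \ref{main}, and let $n$ be large. For a proportion at least $\epsilon$ of the subgroups $\Ga'$ of index $n$ of $\Ga$, there is a prime $p>n^{2/3}$ such that, over a complete extension of $\C_p$, the curve $X_{\Ga'}$ contains an open unit disc $\{|x|<1\}$ with $r+1$ cusps in $\{|x|\le p^{-\epsilon}\}$.
\end{theorem}

Here is the idea. Choose two cusps $a$ and $b$ of $X_\Ga$, and allow the coverings one more branch point $t$, with monodromy an $(r+1)$-cycle. When $t$ tends to $a$, some $r+1$ cusps above $a$ may merge. If $p$ divides the sum of their widths, they are $p$-adically closer to each other than the position of $t$ would suggest. We measure this excess by a radius of convergence, whose logarithm has convexity properties in $t$. We then move $t$ to $b$, where we find modular curves again. Convexity bounds what is lost on the way, and the loss is small when no cusp above $b$ is wide.

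Several ingredients are known. The function $\Delta$ of section \ref{different} is the discriminant function of L\"utkebohmert \cite{Lut}, which we handle as in \cite{CTT}. The convexity of radii of convergence goes back to Hartogs, and is standard for $p$-adic differential equations \cite{CD}. Section \ref{gluing} is a case of rigid patching \cite{Harbater}. Distances between the vertices of a plane tree, as in section \ref{polynomial}, were studied by Zapponi \cite{Zapponi}. The use of $p$-adic logarithms against torsion points follows Coleman \cite{Col1}. For the bad reduction of coverings with three or four branch points, when $p$ divides the order of the monodromy group only once, see Wewers \cite{Wewers} and Bouw and Osserman \cite{BO}. Our primes typically divide that order to a high power, and we never determine a stable reduction.

We expect the principle to fail for almost all subgroups of $\bar\Ga(2)$, but we do not prove it, and our constants $\delta_k$ are very small. The groups with a single cusp, such as $\PSL_2(\Z)$ itself, also escape the method (see Remark \ref{limits}).

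\section{Permutations and the subgroups of $\Ga$}

\subsection{The presentation of $\Ga$}
Fix $\Ga$ as in Theorem \ref{main}. Set $C=X_\Ga$. Let $\Sigma\subset C$ be the set of cusps and elliptic points, let $a\neq b$ be two cusps, and let $o\in C(\bar\Q)-\Sigma$ be a base point.

The group $\Ga$ is a free product $\langle\beta\rangle*\Pi$, where $\beta$ is a loop around $b$. The group $\Pi$ is the free product of cyclic groups $\langle g_s\rangle$, for $s\in\Sigma-\{a,b\}$, and of infinite cyclic groups $\langle h_j\rangle$, $\langle h'_j\rangle$, for $1\le j\le g(C)$. Here $g_s$ is a loop around $s$, of order $2$, $3$ or $\infty$. A loop $\alpha$ around $a$ is given by
\[
\alpha\beta\omega=1,\qquad \omega=\prod_s g_s\prod_j[h_j,h'_j].
\]
The product $\omega$ is not empty, since $\Ga$ is not cyclic.

A homomorphism $\rho:\Ga\to S_n$ defines a covering $X_\rho\to C$ over $\bar\Q$, possibly disconnected. It is \emph{labelled}, meaning that its fiber over $o$ is numbered. Each subgroup of index $n$ is the stabilizer of $1$ for exactly $(n-1)!$ transitive homomorphisms. We give $\Hom(\Ga,S_n)$ the uniform probability.

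The monodromy at any one cusp is uniform in $S_n$, so it has $O(\log n)$ cycles on average. Let $g_s$ have order $e\in\{2,3\}$. Turning an ordered $e$-tuple of distinct fixed points of $\rho(g_s)$ into an $e$-cycle with a marked point is an injective operation. Hence the average number of such tuples is at most $n$. So $\rho(g_s)$ has at most $n^{3/4}$ fixed points, with probability tending to $1$.

\begin{prop}
\label{generic}
Let $g_0$ be an integer. The probability that $X_\rho$ is connected and of genus $\ge g_0$ tends to $1$.
\end{prop}
\begin{proof}
Almost all $\rho$ are transitive, by M\"uller's theorem on free products of negative Euler characteristic \cite{Muller}. We have just seen that almost all have $o(n)$ cusps and elliptic points. The Riemann-Hurwitz formula then gives $2g-2=An/2\pi-o(n)$, where $A>0$ is the covolume of $\Ga$.
\end{proof}

\subsection{The monodromy at two cusps}

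\begin{prop}
\label{independence}
Let $\cA$ and $\cN$ be unions of conjugacy classes of $S_n$. Suppose that $\cA$ has as many even as odd elements. The probability that $\rho(\alpha)\in\cA$ and $\rho(\beta)\in\cN$ is $|\cA||\cN|/n!^2+o(1)$, uniformly in $\cA$ and $\cN$.
\end{prop}
\begin{proof}
For $\bar\Ga(2)$ the two permutations are independent, and there is nothing to prove. In general, write the characteristic functions of $\cA$ and $\cN$ as $\sum a_\psi\psi$ and $\sum n_\psi\psi$, where $\psi$ runs through the irreducible characters. The probability is $\sum a_\psi n_\psi\theta_\psi$, where $\theta_\psi$ is the average of $\psi(\rho(\omega))/\psi(1)$. The trivial character gives the main term, and $a_\psi=0$ for the sign. Since $\sum|a_\psi n_\psi|\le1$, it is enough to see that $\theta_\psi\to0$ uniformly for the other characters. Their degrees are at least $n-1$.

The factors of $\rho(\omega)$ are independent, and their laws are invariant under conjugation. So $\theta_\psi$ is the product of the similar averages for these factors. That average is $0$ for a generator of infinite order and $\psi(1)^{-2}$ for a commutator. For an elliptic generator we use the following consequence of the character bound of \cite{MSP}. There exists $\delta>0$ such that, for $n$ large, one has $|\psi(x)|\le\psi(1)^{1-\delta}$ whenever $x\in S_n$ has at most $n^{3/4}$ fixed points.
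\end{proof}

\subsection{The sets $\cT$ and $\cT^\spe$}
\label{sets}
Fix $r\ge1$, and set $\kappa=1/(2r+2)$. Let $\cW$ be the set of integers $W$ with $(1-\kappa)n<W\le n-2$ that have a prime factor in $(n^{2/3},n^{3/4}]$. This factor $p(W)$ is unique and divides $W$ once. By Mertens' theorem, $|\cW|\sim\kappa n\log(9/8)$. For $W\in\cW$, one has
\begin{equation}
\label{excess}
(r+1)W/r-n\ge n/(2r).
\end{equation}

We call $\sigma\in S_n$ \emph{admissible} if it has $r+1$ cycles of distinct lengths $w_0,\dots,w_r\ge\kappa n$, whose sum $W$ belongs to $\cW$, and if, for $p=p(W)$,
\begin{equation}
\label{subsums}
p\nmid\sum_{i\in I}w_i\quad\text{for every non-empty proper subset $I$ of $\{0,\dots,r\}$.}
\end{equation}
The remaining cycles have length $<\kappa n$. So these $r+1$ \emph{long cycles}, and the prime $p$, are determined by $\sigma$.

Let $\eta\in(0,1/(r+1))$. Let $\cN$ be the set of permutations all of whose cycles have length $\le\eta n$. The ratio $|\cN|/n!$ has a positive limit \cite{Goncharov}.

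Let $\cT$ be the set of quadruples $(\sigma,\gamma,\tau,\rho')$, where $\sigma$ is admissible, $\gamma$ is an $(r+1)$-cycle, $\tau\in\cN$, $\rho'\in\Hom(\Pi,S_n)$ and
\[
\sigma\gamma\tau\rho'(\omega)=1.
\]
The quadruple is \emph{special} if the support of $\gamma$ meets every long cycle of $\sigma$. The special quadruples form a subset $\cT^\spe$. Denote by $N_r\le n^{r+1}$ the number of $(r+1)$-cycles, and set
\[
M=N_r\,|\cN|\,|\Hom(\Pi,S_n)|.
\]
As $\sigma$ is determined by the other entries, one has $|\cT|\le M$.

\begin{prop}
\label{special}
There exists $c_r>0$, depending only on $r$, such that for each $\eta$ one has $|\cT^\spe|\ge c_rM$ when $n$ is large.
\end{prop}
\begin{proof}
The implied constants below depend only on $r$. Let $\cA$ be the set of permutations having a cycle whose length lies in $\cW$. It has density $\sum_{W\in\cW}1/W\gg1$. It has as many even as odd elements, because $n-W\ge2$. By Proposition \ref{independence}, there are $\gg M/N_r$ homomorphisms $\rho$ with $\rho(\alpha)\in\cA$ and $\rho(\beta)\in\cN$.

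Fix such a $\rho$, with a cycle of $\rho(\alpha)$ of length $W\in\cW$. Since $W-(r+1)\kappa n\ge n/4$, there are $\gg n^r$ decompositions $W=w_0+\dots+w_r$ with all $w_i\ge\kappa n$. Only $O(n^r/p)$ of them have two equal terms or violate \eqref{subsums}. Choose one of the others and a starting point on the cycle. Cut the cycle into consecutive arcs of lengths $w_i$, and close each arc into a cycle. This changes $\rho(\alpha)$ into an admissible $\sigma$, and $\gamma=\sigma^{-1}\rho(\alpha)$ permutes cyclically the last points of the arcs. Each $\sigma$ is obtained $r+1$ times. So $\rho$ provides $\gg n^{r+1}$ special quadruples $(\sigma,\gamma,\rho(\beta),\rho|_\Pi)$, each of which determines $\rho$.
\end{proof}

\section{The coverings of a $p$-adic disc}

Let $p$ be a prime with $p^2>n$. Let $K$ be a complete algebraically closed extension of $\C_p$. We suppose that its valuation $v$ takes all real values, and that its residue field is transcendental over $\bar{\mathbb{F}}_p$. We normalize $v(p)=1$ and $|x|=p^{-v(x)}$. Curves over $K$ are regarded as Berkovich spaces.

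\subsection{Reminder on the different}
\label{different}

\begin{lemma}
\label{disc}
Let $z$ be an analytic function on an open disc, with at least two distinct zeros and with $d<\infty$ zeros counted with multiplicity. If $dz$ vanishes only at zeros of $z$, then $p$ divides $d$.
\end{lemma}
\begin{proof}
Near the boundary, the term of degree $d$ dominates the power series $z$. If $p\nmid d$, its derivative dominates $z'$, so $z'$ has $d-1$ zeros. The zeros of $z$ account for at most $d-2$ of them.
\end{proof}

Let $f$ be a finite morphism of degree $n$ from a smooth proper curve $X$, possibly disconnected, to a smooth proper curve. Let $D$ be an open disc in the latter, identified with the unit disc by a rational function $z$. We write $z$ for $z\circ f$ as well. In this section, the \emph{cusps} are the zeros of $z$ in $f^{-1}(D)$, and their \emph{widths} are their multiplicities.

For $\lambda>0$, a \emph{piece of level $\lambda$} is a connected component of the part of $f^{-1}(D)$ where $v(z)>\lambda$. By the simultaneous semistable reduction theorem (see \cite{CTT}), $X$ has a skeleton containing the inverse image of the segment that joins the center of $D$ to its boundary. We include legs going to the cusps and to the ramification points. A level $\lambda$ is \emph{regular} if $v(z)\ne\lambda$ at all vertices. This excludes finitely many levels.

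A piece $U$ of regular level has $e(U)\ge1$ ends, which are the edges through which the skeleton leaves $U$, and it has $c(U)\ge1$ cusps. Its genus $g(U)$ is the first Betti number of its skeleton plus the genera of its vertices. Set
\[
\chi(U)=2g(U)-2+e(U)+c(U).
\]
One has $\chi(U)\ge c(U)-1\ge0$, and $\chi(U)=c(U)-1$ exactly when $U$ is an open disc. Let $\ram(U)$ be the degree of the ramification divisor of $f$ on $U$ away from the cusps. Write $\chi_U(\lambda)$ and $\ram_U(\lambda)$ for the sums of these numbers over the pieces of level $\lambda$ contained in $U$. We drop the index for the sums over all pieces.

\begin{prop}
\label{budget}
Let $U$ be a piece of regular level $\lambda_0$, on which $f$ has degree $d$. One has
\[
\int_{\lambda_0}^\infty(\chi_U-\ram_U)(\lambda)\,d\lambda\le d.
\]
Consequently $\int_0^\infty(\chi-\ram)(\lambda)\,d\lambda\le n$.
\end{prop}
\begin{proof}
Let $p^{-\delta}$ be the K\"ahler norm of $dz/z$ \cite[\S\S2, 4]{CTT}. The function $\delta$ is continuous on the skeleton. On the annulus of an edge or leg, with coordinate $x$, one has $dz/z=\phi\,dx/x$ and $\delta=v(\phi)$.

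Consider a vertex of genus $g$. After scaling, $dz/z$ reduces to a non-zero differential on the residual curve. Its order at the point given by an edge or leg is one less than the outgoing slope of $\delta$, and it has no other zero or pole. So the outgoing slopes add up to $2g-2$ plus the valence. The slope is $0$ on the leg of a cusp. On the leg of another ramification point, it is the ramification index. Summing over the vertices of a piece $U'$, we find that the slopes of $\delta$ going out through its ends add up to $\chi(U')-\ram(U')$.

On an edge lying over the segment with degree $m$, one has $z=cx^m(1+u)$ with $|u|<1$. So $|\phi|\le1$, and the constant coefficient of $\phi$ is $m$. Thus $0\le\delta\le v(m)\le1$ on that edge.

Let $\Delta(\lambda)$ be the sum of the numbers $m\delta$ over the ends of the pieces of level $\lambda$ in $U$. It lies in $[0,d]$. It extends continuously to the levels that are not regular, since the degrees of the edges on either side of a vertex have the same sum. Lengths are multiplied by $m$ under $f$, so $\Delta'=-(\chi_U-\ram_U)$. The first inequality follows. For the second, sum over $U$ and let $\lambda_0$ tend to $0$.
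\end{proof}

\subsection{The depth of a cusp}
Let $P$ be a cusp of width $w$. Choose a local parameter $q$ at $P$ with $q^w=z$. The \emph{depth} $\ell(P)$ is the infimum of the $\lambda>0$ for which the local inverse of $q$ extends to an analytic map from the disc $\{w\,v(q)>\lambda\}$ to $f^{-1}(D)$. It is finite.

For such a $\lambda$, this map goes onto the piece containing $P$, since both are finite over $\{v(z)>\lambda\}$. That piece has degree at least $w$, so the map is an isomorphism. Thus, at the levels beyond $\ell(P)$, the piece of $P$ is the Kummer covering $q\mapsto q^w$. In particular it contains no other cusp.

\begin{prop}
\label{kummer}
Suppose that $P$ lies in a piece $U$ of regular level $\lambda$ with $\chi(U)=0$. If $p\nmid w$, then $\ell(P)\le\lambda$. If $\ram(U)=0$, then $\ell(P)\le\lambda+w$.
\end{prop}
\begin{proof}
The piece is a unit disc, on which $z=cx^wu(x)$ with $v(c)=\lambda$, $u(0)=1$ and $|u-1|<1$. If $p\nmid w$, the binomial series for $u^{1/w}$ converges, and $q=c^{1/w}xu^{1/w}$ is a coordinate on $U$.

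Suppose $\ram(U)=0$, and write $\log u=\sum u_ix^i$. The series $w+\sum iu_ix^i$ has no zero in the disc, so $|u_i/w|\le1/|i|$. For $v(x)>1$, this gives $v(w^{-1}\log u)>1$, and the exponential of $w^{-1}\log u$ converges. So $q$ is a coordinate on $\{v(x)>1\}$, which is the piece of level $\lambda+w$.
\end{proof}

\begin{prop}
\label{narrow}
Suppose that $f$ is unramified over $D-\{0\}$, and that all widths are at most $m\le n$. Then all depths are at most
\[
L(m)=2m\log(n/m)+2m.
\]
\end{prop}
\begin{proof}
Set $J(\lambda)=\int_\lambda^\infty\chi$. A piece with $\chi(U)=0$ contains only pieces of the same kind. A piece with $\chi(U)\ge1$ has degree at most $m\,c(U)\le2m\chi(U)$. Proposition \ref{budget} gives $J(0)\le n$ and
\[
J(\lambda)\le2m\chi(\lambda)=-2mJ'(\lambda)
\]
at regular levels. Hence $J(\lambda_1)\le m$ for $\lambda_1=2m\log(n/m)$. Since $\chi$ takes non-negative integral values, it vanishes at some regular level below any given number $>\lambda_1+m$. We conclude by Proposition \ref{kummer}.
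\end{proof}

Let $P_0,\dots,P_r$ be distinct cusps whose widths satisfy \eqref{subsums}. Set $S=\sum_i\ell(P_i)$.

\begin{prop}
\label{sum}
\begin{enumerate}
\item Suppose that $f$ has a single ramification point over $D-\{0\}$, of index $r+1$, at which $v(z)=\mu$. Then $S\le2n+2r\mu$.
\item Suppose that $f$ is unramified over $D-\{0\}$. Then $S\le2n$. If $S\ge(1+\epsilon)n$ with $\epsilon>0$, then $X$ contains an open unit disc, with coordinate $x$, such that $x(P_0)=0$ and $v(x(P_i))\ge\epsilon/2$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
One has $S=\int_0^\infty N(\lambda)\,d\lambda$, where $N(\lambda)$ counts the $i$ with $\ell(P_i)>\lambda$. Each $w_i$ is prime to $p$. By Proposition \ref{kummer}, at a regular level the cusps so counted lie in pieces with $\chi(U)\ge1$. For these pieces $c(U)\le\chi(U)+1\le2\chi(U)$. So $N\le2\chi$, and both upper bounds follow from Proposition \ref{budget}.

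Consider the unramified case. A piece contributes at most $\chi(U)$ to $N(\lambda)$, unless it is a disc with at least two cusps, all of them among the $P_i$. By Lemma \ref{disc} and \eqref{subsums}, the cusps of such a disc are exactly $P_0,\dots,P_r$. Let $\Lambda$ be the set of regular levels at which such a disc exists. One has $N\le\chi$ outside $\Lambda$ and $N\le\chi+1$ on $\Lambda$. So $\Lambda$ has measure at least $S-n\ge\epsilon n$.

Choose $\lambda_1,\lambda_2\in\Lambda$ with $\lambda_2-\lambda_1\ge\epsilon n/2$. Identify the disc of level $\lambda_1$ with the unit disc, so that $x(P_0)=0$. Let $R=\max|x(P_i)|$ and $W=\sum w_i$. At the Gauss point of radius $R$, one has $|z|=p^{-\lambda_1}R^W$. This point lies on the path between two of the $P_i$, hence in the disc of level $\lambda_2$. So $R^W<p^{-\epsilon n/2}$. As $W\le n$, we get $R<p^{-\epsilon/2}$.
\end{proof}

\subsection{The polynomial covering}
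\label{polynomial}

\begin{prop}
\label{poly}
Let $w_0,\dots,w_r$ satisfy \eqref{subsums}, and suppose that their sum $W$ has $v(W)=1$. Let $y=\prod_i(x-x_i)^{w_i}$, with distinct $x_i\in K$. Suppose that $y(0)=1$ and that $y$ has ramification index $r+1$ at $x=0$. Then each $x_i$ has depth at least $W/r$ over the disc $\{|y|<1\}$.
\end{prop}
\begin{proof}
One has $y'/y=Wx^r/\prod_i(x-x_i)$. Taking residues, we get
\begin{equation}
\label{residues}
w_i\prod_{j\ne i}(x_i-x_j)=Wx_i^r.
\end{equation}
Let $R$ be the least distance between two roots, and let $x_i$ belong to a pair that attains it. Then $R^r\le|x_i|^r/p$, so $|x_i|>R$. Lemma \ref{disc} applies to every open disc centered at $x_i$ of radius slightly larger than $R$. By \eqref{subsums}, such a disc contains all the roots. So the roots are at mutual distance $R$ and have the same absolute value, which is $1$ since $y(0)=1$. Now \eqref{residues} gives $R=p^{-1/r}$. The closed disc of radius $R$ containing the roots satisfies $v(y)\ge W/r$. Hence, at any level $<W/r$, all the roots lie in one piece.
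\end{proof}

\subsection{Divisors supported on a small disc}

\begin{prop}
\label{rank}
Let $X$ be a connected smooth proper curve over $K$, of genus $g\ge r^2$, which contains an open unit disc. Let $P_0=0,P_1,\dots,P_r$ be distinct points of this disc, of valuation $\ge\epsilon>0$. If $p>\max(2r,4/\epsilon)$, the classes of the $P_i-P_0$ generate a group of rank at least $r/2$.
\end{prop}
\begin{proof}
Set $R=p^{\epsilon/2}$. Rescale the coordinate so that the disc is $\{|x|<R\}$ and the numbers $x_i=x(P_i)$ satisfy $|x_i|\le1/R$. Let $V=X-\{|x|\le1/R\}$. It is connected, and its only end is the annulus $A=\{1/R<|x|<R\}$. For $1/R<\theta<R$, the space $X-\{|x|<\theta\}$ is affinoid, and an analytic function on it attains its maximum on the circle $|x|=\theta$. By the residue theorem \cite{Col2}, an analytic differential on $V$ has residue $0$ on $A$.

For a non-zero Laurent series $\phi$ on $A$, let $\nu(\phi)$ be the least exponent whose coefficient has the largest absolute value. One has $\nu(\phi\phi')=\nu(\phi)+\nu(\phi')$. On a vector space of dimension $d$, the function $\nu$ takes at least $d$ values. Indeed, choose one value, and use induction on the hyperplane where the corresponding coefficient vanishes.

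The integers $-\nu(\phi)$, for $\phi\ne0$ analytic on $V$, form a semigroup $H$. Write a non-zero regular differential of $X$ as $\xi\,dx/x$ on $A$. Then $\nu(\xi)\ge1$. Moreover $\nu(\xi)\notin H$, for otherwise some $\phi\xi\,dx/x$ would have a non-zero residue. So $H$ misses at least $g$ positive integers.

Let $d$ be the rank of the lattice of principal divisors $\sum_{i=1}^rm_i(P_i-P_0)$. We must show that $d\le r/2$. A function $u$ with such a divisor can be scaled so that, on the disc,
\[
u=u_0(x)\prod_{i=1}^r(1-x_i/x)^{m_i},
\]
where $u_0$ is invertible and $u_0(0)=1$. Then $|u-1|<1$ on $A$, hence on $V$. So $\log u$ is analytic on $V$. Its expansion on $A$ is
\[
-\sum_{j\ge1}\frac{s_j}{j}x^{-j}+(\text{positive powers of }x),\qquad s_j=\sum_{i=1}^rm_ix_i^j.
\]
The $m_i$ are determined by $s_1,\dots,s_r$. Therefore these logarithms span a $K$-vector space $E$ of dimension $d$, whose elements have expansions of the same form with $m_i\in K$.

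Let $\phi\in E$ be non-zero. It has no constant term, so $\nu(\phi)\ne0$. If $\nu(\phi)>0$, its norm on $|x|=\theta$, for $\theta$ slightly less than $1$, would be smaller than its norm on $|x|=1$. This contradicts the maximum principle. So $\nu(\phi)<0$.

We claim that $\nu(\phi)\ge-r$. Let $\mu=\max_{j\le r}|s_j|=\max_{j\le r}|s_j/j|$. The $s_j$ satisfy the linear recurrence with characteristic polynomial $\prod_{i=1}^r(T-x_i)$. By induction, $|s_j|\le\mu R^{r-j}$ for all $j\ge1$. For $j>r$, one has $R^{r-j}<|j|$. This is clear if $j<p$, and for $j\ge p$ it follows from
\[
(j-r)\epsilon/2\ge j\epsilon/4>j/p\ge v(j).
\]
So $|s_j/j|<\mu$ for $j>r$, which proves the claim.

Thus $H$ contains $d$ integers between $1$ and $r$. If $d>r/2$, these include either $1$ or two consecutive integers. Then $H$ contains every integer $\ge r^2$, and misses fewer than $r^2\le g$ positive integers. This is a contradiction.
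\end{proof}

\section{The Hurwitz curve and its degenerations}

Until section \ref{failure}, we fix a conjugacy class $\cC$ of admissible permutations, with its numbers $w_i$, $W$ and $p$. Let $\cT_\cC$ and $\cT^\spe_\cC$ be the subsets of $\cT$ and $\cT^\spe$ where $\sigma\in\cC$. We suppose that $\cT_\cC$ is not empty. We embed $\bar\Q$ in $\C_p$.

\subsection{The Hurwitz curve}
Set $\Sigma'=\Sigma\cup\{o\}$ and $B=C-\Sigma'$. For each $s\in\Sigma'$, choose $z_s\in\bar\Q(C)$ with a simple zero at $s$, independently of $n$. We take $z_a$ regular outside $o$. When $n$ is large, so is $p$. Then $C$ has good reduction, the residue discs $D_s$ of the points of $\Sigma'$ are disjoint, and $z_s$ identifies $D_s$ with the unit disc.

For $t\in B(K)$, let $\cH_t$ be the set of isomorphism classes of labelled coverings of degree $n$ of $C_K$, unramified outside $\Sigma\cup\{t\}$, with the following local monodromy. It lies in $\cC$ at $a$, it is an $(r+1)$-cycle at $t$, it lies in $\cN$ at $b$, and its order at an elliptic point divides the order of that point. By Riemann's existence theorem, $|\cH_t|=|\cT_\cC|$.

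These coverings form an algebraic family. Indeed, over $\C$, the curves $C-\Sigma-\{t\}$ are the fibers of a topological fibration over $B$, with the section $o$. So their labelled coverings are the points of a finite covering space $\cH\to B$, which carries a tautological family. All this is algebraic and defined over $\bar\Q$ \cite{SGA1}. By Abhyankar's lemma, normalization gives a finite morphism $\mathcal{X}\to\cH\times C$, with $\mathcal{X}$ smooth over $\cH$, whose fibers are our coverings.

Let $X$ be a covering of $C_K$ whose monodromy at $a$ lies in $\cC$. Let $S(X)$ be the sum of the depths, over $D_a$, of the $r+1$ cusps given by the long cycles. Set
\[
F(X)=\max(0,S(X)-n).
\]
For $X\in\cH_t$, set also
\[
G(X)=\max\bigl(0,S(X)-n-r\,v(z_a(t))\bigr).
\]
Denote by $\bar F(t)$ and $\bar G(t)$ the averages of these functions over $\cH_t$.

\subsection{Convexity}
Choose $t_0\in B(K)$ whose reduction is generic over $\bar{\mathbb{F}}_p$. For $s\in\Sigma'$ and a rational number $\mu>0$, choose $t(s,\mu)\in D_s(K)$ such that $z_s(t(s,\mu))/p^\mu$ is a unit with transcendental residue. Set $t(s,0)=t_0$.

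\begin{prop}
\label{convex}
Each of the functions $\Phi=\bar F$ and $\Phi=\bar G$ has the following properties.
\begin{enumerate}
\item For $s\in\Sigma'$, the function $\mu\mapsto\Phi(t(s,\mu))$ is convex on $\Q_{\ge0}$.
\item For any positive rational numbers $\mu_s$, one has
\[
\sum_{s\in\Sigma'}\frac{\Phi(t(s,\mu_s))-\Phi(t_0)}{\mu_s}\ge0.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Consider first $\Phi(t)=-v(g(t))$, where $g\ne0$ is regular on $B_{\C_p}$. Property (1) is read from the Laurent expansion of $g$ on $D_s-\{s\}$. Scale $g$ so that it has a non-zero reduction $\bar g$. The initial slope in the direction $s$ is the opposite of the order of $\bar g$ at the reduction of $s$. Since $\bar g$ has no pole elsewhere, these slopes have a non-negative sum. With (1), this gives (2).

Both properties are preserved by positive multiples and by pointwise limits. They are preserved by finite maxima too: for (2), use a function that attains the maximum at $t_0$.

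Replace $\cH$ by a finite \'etale covering of constant degree, which does not change the averages. We can then suppose that the long cusps are sections $P_i$ of $\mathcal{X}\to\cH$, with formal parameters $q_i$ such that $q_i^{w_i}=z_a$. Choose finitely many generators $y_j$ of the ring of the affine part of $\mathcal{X}$ lying over $\cH\times(C-\{o\})$. Expand $y_j=\sum_ka_{ijk}q_i^k$ along $P_i$. The $a_{ijk}$ are regular functions on $\cH$. At a point $h\in\cH(K)$, the inverse of $q_i$ extends to a disc over $D_a$ exactly when all these series converge on that disc. So
\[
\ell(P_i(h))=\lim_{k_0\to\infty}\ \lim_{k_1\to\infty}\ \max\Bigl(0,\ \max_{j,\ k_0\le k\le k_1}-\frac{w_i}{k}\,v(a_{ijk}(h))\Bigr).
\]
The inner limits are finite, because the series have positive radii of convergence.

It follows that $F$ and $G$ are iterated pointwise limits of functions of the form $N^{-1}\max_l(-v(g_l))$, where $N$ is a positive integer, the $g_l$ are finitely many regular functions on $\cH_{\C_p}$, and $g_0=1$. Consider the norm, from $\cH$ to $B$, of the linear form $\sum_lg_lT_l$. It is a polynomial in the $T_l$, whose coefficients $g'$ are regular on $B_{\C_p}$. By Gauss's lemma,
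\[
\sum_{h\mapsto t}\max_l\bigl(-v(g_l(h))\bigr)=\max_{g'}\bigl(-v(g'(t))\bigr).
\]
The right-hand side has properties (1) and (2). As the fibers of $\cH\to B$ are finite, we can pass to the limit in the sum.
\end{proof}

\subsection{The degenerations at $a$ and $b$}
\label{gluing}
To a quadruple $(\sigma,\gamma,\tau,\rho')\in\cT_\cC$ we attach two labelled coverings $X_a$ and $X_b$ of $C$. They are given by the homomorphisms that extend $\rho'$ and send $(\alpha,\beta)$ to $(\sigma\gamma,\tau)$ and to $(\sigma,\gamma\tau)$ respectively.

We also attach two coverings $Y_a$ and $Y_b$ of the projective line with coordinate $y$, unramified outside $0$, $1$ and $\infty$. Both have monodromy $\gamma$ at $1$. The covering $Y_a$ has monodromy $\sigma$ at $0$ and $(\sigma\gamma)^{-1}$ at $\infty$. The covering $Y_b$ has monodromy $\tau$ at $0$ and $(\gamma\tau)^{-1}$ at $\infty$. Depths above $\infty$ are taken over the disc $\{|y|>1\}$, with the coordinate $1/y$.

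\begin{prop}
\label{glue}
Let $s\in\{a,b\}$. Suppose that, for every quadruple in $\cT_\cC$, all depths of $X_s$ above $s$ and of $Y_s$ above $\infty$ are less than $\lambda$. Let $t\in D_s(K)-\{s\}$ satisfy $\mu=v(z_s(t))>2\lambda$. There is a bijection $\cT_\cC\to\cH_t$ with the following property. The image of a quadruple coincides with $X_s$ outside the subdisc $\{v(z_s)\ge\mu-\lambda\}$ of $D_s$. It coincides with $Y_s$ over the subdisc $\{v(z_s)>\lambda\}$, by means of $y=z_s/z_s(t)$.
\end{prop}
\begin{proof}
For $\pi\in S_n$, let $\cK_\pi$ be the covering of $\mathbb{G}_m$ with monodromy $\pi$. It is a disjoint union of Kummer coverings. An isomorphism between two such coverings over an annulus is given by a permutation of components and by roots of unity. So it extends to $\mathbb{G}_m$.

Let $\pi$ be the monodromy of $X_s$ at $s$. Over $\{v(z_s)>\lambda\}$, deprived of $s$, the covering $X_s$ is isomorphic to $\cK_\pi$. We fix such an isomorphism, depending only on $X_s$. Riemann's existence theorem, with a tangential base point at $\infty$, identifies the factorizations $\pi=\sigma\gamma$ (or $\pi=\gamma\tau$) with the isomorphism classes of coverings $Y_s$ equipped with an isomorphism to $\cK_\pi$ near $\infty$. By hypothesis, this isomorphism extends to $\{v(y)<-\lambda\}$. Fix a compatible system of roots of $z_s(t)$, in order to pass from $y$ to $z_s$.

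Both $X_s$ and $Y_s$ are now identified with $\cK_\pi$ over the annulus $\{\lambda<v(z_s)<\mu-\lambda\}$. We glue them along it. The result is a finite analytic covering of $C_K$. It is algebraic by GAGA, and it belongs to $\cH_t$.

Suppose that two quadruples give isomorphic labelled coverings. Restrict the isomorphism to the outer part. By the first paragraph, this restriction extends to an isomorphism between the two labelled coverings $X_s$. So they are equal, and the extension is the identity. The restriction to the inner part extends likewise to an isomorphism between the two coverings $Y_s$, compatible with their identifications to $\cK_\pi$. So the two factorizations of $\pi$ are equal. Our map is therefore injective, and it is bijective because $|\cH_t|=|\cT_\cC|$.
\end{proof}

Set $m=(r+1)\eta n$. The next inequality no longer involves the moving point.

\begin{prop}
\label{key}
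One has
\[
\sum_{\cT_\cC}F(X_b)\ge\frac{n}{2r}\,|\cT^\spe_\cC|-6rL(m)\,|\cT_\cC|.
\]
\end{prop}
\begin{proof}
Set $\theta=|\cT^\spe_\cC|/|\cT_\cC|$. We move $t$ from $a$ to $t_0$, and then from $t_0$ to $b$.

Apply Proposition \ref{glue} at $t(a,\mu)$, with $\lambda$ fixed and $\mu\to\infty$. Every cusp above $a$ of the glued covering has depth at most $\mu+O(1)$, since its depth in $Y_a$ is finite. If the quadruple is not special, some long cycle is disjoint from the support of $\gamma$. The corresponding component of $Y_a$ is a Kummer covering, so its cusp has depth at most $\lambda$ after gluing. Then $S\le r\mu+O(1)$, and $G=O(1)$.

If the quadruple is special, the long cycles of $\sigma$ merge into one cycle of $\sigma\gamma$. The corresponding component of $Y_a$ has degree $W$ and is totally ramified over $\infty$. It has genus $0$, by the Riemann-Hurwitz formula. In a suitable coordinate, it is a polynomial as in Proposition \ref{poly}. So each long cusp has depth at least $\mu+W/r$ after gluing. By \eqref{excess},
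\[
\mu+n/(2r)\le G\le\mu+O(1).
\]

Therefore the convex function $\bar G(t(a,\mu))-\theta\mu$ is bounded above as $\mu\to\infty$, and so it is non-increasing. It is at least $\theta n/(2r)$ for $\mu$ large. Since $v(z_a(t_0))=0$, we obtain
\begin{equation}
\label{gauss}
\bar F(t_0)=\bar G(t_0)\ge\theta n/(2r).
\end{equation}

By Proposition \ref{sum}, one has $\bar F(t(a,\mu))\le n+2r\mu$, and $\bar F(t(s,\mu))\le n$ for $s\ne a$. In Proposition \ref{convex}(2), let $\mu_s$ tend to infinity for all $s\ne b$. We get, for every rational $\mu>0$,
\begin{equation}
\label{loss}
\bar F(t(b,\mu))\ge\bar F(t_0)-2r\mu.
\end{equation}

Finally, an orbit of the group generated by $\gamma$ and $\tau$ is a union of at most $r+1$ cycles of $\tau$. So the cycles of $\gamma\tau$ have length at most $m$. By Proposition \ref{narrow}, the depths of $X_b$ above $b$ and of $Y_b$ above $\infty$ are at most $L(m)$. Choose a rational $\mu$ with $2L(m)<\mu\le3L(m)$. Proposition \ref{glue} applies at $t(b,\mu)$, and the glued covering coincides with $X_b$ over $D_a$. Hence $\bar F(t(b,\mu))$ is the average of $F(X_b)$ over $\cT_\cC$. It remains to combine \eqref{gauss} and \eqref{loss}.
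\end{proof}

\subsection{About the rank of the cuspidal group}
\label{failure}
We can now prove the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{collision}]
Set $\epsilon_0=c_r/(8r)$, with $c_r$ as in Proposition \ref{special}. The ratio $L(m)/n$ depends only on $r$ and $\eta$, and it tends to $0$ with $\eta$. Fix $\eta$, in terms of $r$, so that $6rL(m)\le2\epsilon_0n$. Sum Proposition \ref{key} over the admissible classes, each taken with its own prime. For $n$ large, we get
\[
\sum_{\cT}F(X_b)\ge4\epsilon_0nM-2\epsilon_0nM=2\epsilon_0nM.
\]
There are at most $M$ terms, and each is at most $n$ by Proposition \ref{sum}. So at least $\epsilon_0M$ quadruples satisfy $F(X_b)\ge\epsilon_0n$.

A quadruple is determined by $X_b$ and $\gamma$. So the inequality $F(X_\rho)\ge\epsilon_0n$ holds for at least $\epsilon_0M/N_r$ homomorphisms $\rho$ with $\rho(\alpha)$ admissible. They form a proportion at least $\epsilon_0|\cN|/n!$ of $\Hom(\Ga,S_n)$, and this number has a positive limit depending only on $r$. By Proposition \ref{sum}(2), for each of them the $r+1$ long cusps have valuation $\ge\epsilon_0/2$ in some open unit disc of $X_\rho$. By Proposition \ref{generic}, we lose a proportion $o(1)$ by keeping only the transitive homomorphisms.
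\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{collision} with $r=2k-1$. By Proposition \ref{generic}, almost all the curves have genus $\ge r^2$. Since $p>n^{2/3}$, Proposition \ref{rank} applies when $n$ is large. The differences of the long cusps generate a group of rank at least $r/2$, hence at least $k$. This rank is the same over $K$, over $\bar\Q$ and over $\C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Scholl's theorem \cite{Scholl}, a cuspidal divisor of degree $0$ is torsion if and only if its Eisenstein series has algebraic Fourier coefficients. This gives (1). Almost all pairs of permutations generate a group containing the alternating group \cite{Dixon}. The Belyi map then has no non-trivial automorphism, so it is defined over its field of moduli. Each long cusp is the only cusp of its width above $a$, so it is rational over that field. This gives (2).
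\end{proof}

\begin{remark}
\label{limits}
The second cusp is needed because the monodromy $\gamma\tau$ must be allowed at $b$. At an elliptic point, $\gamma\tau$ would have the required order only for a proportion $o(1)$ of the quadruples. An inequality between averages says nothing about so small a set. Likewise, the proof cannot reach density one as it stands, since the conditions imposed on the widths above $a$ and above $b$ already have small probability.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BM1}
D.~Banerjee and L.~Merel, \emph{The Eisenstein cycles and Manin-Drinfeld properties}, arXiv:2204.06379.

\bibitem{BM2}
D.~Banerjee and L.~Merel, \emph{The Heisenberg covering of the Fermat curve}, arXiv:2210.04439.

\bibitem{Belyi}
G.~V. Belyi, \emph{Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

\bibitem{BO}
I.~Bouw and B.~Osserman, \emph{Some 4-point Hurwitz numbers in positive characteristic}, Trans. Amer. Math. Soc. \textbf{363} (2011).

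\bibitem{Buonerba}
F.~Buonerba, \emph{Belyi maps with bounded ramification and universal curves}, arXiv:2612.27302.

\bibitem{Burrin}
C.~Burrin, \emph{The Manin-Drinfeld theorem and the rationality of Rademacher symbols}, arXiv:2012.01147.

\bibitem{CD}
G.~Christol and B.~Dwork, \emph{Modules diff\'erentiels sur des couronnes}, Ann. Inst. Fourier \textbf{44} (1994).

\bibitem{CTT}
A.~Cohen, M.~Temkin and D.~Trushin, \emph{Morphisms of Berkovich curves and the different function}, Adv. Math. \textbf{303} (2016).

\bibitem{Col1}
R.~Coleman, \emph{Torsion points on curves and $p$-adic abelian integrals}, Ann. of Math. \textbf{121} (1985).

\bibitem{Col2}
R.~Coleman, \emph{Reciprocity laws on curves}, Compositio Math. \textbf{72} (1989).

\bibitem{Dixon}
J.~D. Dixon, \emph{The probability of generating the symmetric group}, Math. Z. \textbf{110} (1969).

\bibitem{Drinfeld}
V.~G. Drinfeld, \emph{Two theorems on modular curves}, Funct. Anal. Appl. \textbf{7} (1973).

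\bibitem{Goncharov}
V.~Goncharov, \emph{Du domaine de l'analyse combinatoire}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{8} (1944).

\bibitem{SGA1}
A.~Grothendieck, Rev\^etements \'etales et groupe fondamental (SGA 1), Lecture Notes in Math. 224, Springer (1971), expos\'es XII and XIII.

\bibitem{Harbater}
D.~Harbater, \emph{Patching and Galois theory}, in Galois groups and fundamental groups, Math. Sci. Res. Inst. Publ. 41 (2003).

\bibitem{Lut}
W.~L\"utkebohmert, \emph{Riemann's existence problem for a $p$-adic field}, Invent. Math. \textbf{111} (1993).

\bibitem{Manin}
Yu.~I. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972).

\bibitem{Muller}
T.~M\"uller, \emph{Subgroup growth of free products}, Invent. Math. \textbf{126} (1996).

\bibitem{MSP}
T.~M\"uller and J.-C. Schlage-Puchta, \emph{Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks}, Adv. Math. \textbf{213} (2007).

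\bibitem{MR}
V.~K. Murty and D.~Ramakrishnan, \emph{The Manin-Drinfeld theorem and Ramanujan sums}, Proc. Indian Acad. Sci. Math. Sci. \textbf{97} (1987).

\bibitem{Rohrlich}
D.~E. Rohrlich, \emph{Points at infinity on the Fermat curves}, Invent. Math. \textbf{39} (1977).

\bibitem{Scholl}
A.~J. Scholl, \emph{Fourier coefficients of Eisenstein series on non-congruence subgroups}, Math. Proc. Cambridge Philos. Soc. \textbf{99} (1986).

\bibitem{Wewers}
S.~Wewers, \emph{Three point covers with bad reduction}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Zapponi}
L.~Zapponi, \emph{The arithmetic of prime degree trees}, Int. Math. Res. Not. (2002).

\end{thebibliography}
\end{document}
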